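\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Interior curvature estimates with H\"older data]{Interior curvature estimates for admissible solutions of curvature quotient equations with H\"older data}
\author{Claude}
\date{Autonomous unpublished manuscript}

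\begin{document}

\begin{abstract}
We prove interior curvature estimates for $k$-admissible solutions of $(\sigma_k/\sigma_l)(\kappa[u])=\psi(x,u)$ with $k-l\le2$, in all dimensions and with no convexity assumption. The positive function $\psi$ need only be H\"older continuous with exponent $\alpha>2/3$. For every $l\ge1$ the estimate fails at $\alpha=2/3$, while for the scalar curvature equation any $\alpha>0$ suffices. The main tool is a maximum principle for a convex envelope attached to the graph, in which the equation is never differentiated. An application to the prescribed special Lagrangian curvature equation is given.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $u$ be a $C^2$ function on a domain in $\R^n$, and let $\kappa[u]=(\kappa_1,\dots,\kappa_n)$ be the principal curvatures of its graph, signed so that they are nonnegative when $u$ is convex. Write $\sigma_j$ for the $j$-th elementary symmetric polynomial, with $\sigma_0=1$. Among the Weingarten equations studied by Caffarelli, Nirenberg and Spruck \cite{CNS} and their successors, the basic examples are
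\begin{equation}\label{eq}
\left(\frac{\sigma_k}{\sigma_l}\right)(\kappa[u])=\psi(x,u(x)),\qquad 0\le l<k\le n .
\end{equation}
They include the equations of prescribed scalar, Gauss and harmonic curvature, and they are elliptic on the following class of functions.

\begin{definition}
A $C^2$ function $u$ is \emph{$k$-admissible} if $\kappa[u]$ takes its values in the G\r{a}rding cone
$\Gamma_k=\{\kappa\in\R^n:\sigma_1(\kappa)>0,\dots,\sigma_k(\kappa)>0\}$.
\end{definition}

We ask when the curvature of a $k$-admissible solution is bounded in the interior in terms of its $C^1$ norm. There is no such bound if $k-l\ge3$, by examples of Urbas \cite{Urbas} and Liu \cite{Liu2}. For $l=k-1$ and $\psi\in C^{1,1}$ the bound comes from the work of Sheng, Urbas and Wang \cite{SUW}. For $l=k-2\ge 1$ and $\psi\in C^{1,1}$, Liu \cite{Liu1} treated $k=n$. Wang \cite{Wang} treated $k<n$ for solutions that are convex or $(k+1)$-admissible, and left the $k$-admissible case open. For \emph{constant} $\psi$ the extra convexity was then removed by Qiu and Yan \cite{QY1} when $k=2$, and by Han and Ma \cite{HM} when $3\le k<n$. Further references are collected in Section \ref{sec:lit}.

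We prove the estimate on the whole cone $\Gamma_k$ for variable $\psi$, and we find the H\"older regularity of $\psi$ that it requires.

\begin{theorem}\label{thm:main}
Let $2\le k\le n$ and $l\in\{k-1,k-2\}$. Let
\[
\tfrac23<\alpha\le1\quad\text{if } l\ge1,\qquad\qquad 0<\alpha\le1\quad\text{if } l=0 .
\]
Suppose that $u\in C^2(B_{r_0})$ is a $k$-admissible solution of \eqref{eq} with $|u|+|Du|\le L$, where $\psi\ge1/L$ and $\|\psi\|_{C^{0,\alpha}(B_{r_0}\times[-L,L])}\le L$. Then
\begin{equation}\label{est}
\sup_{B_{r_0/2}}|\kappa[u]|\le C(n,k,l,\alpha,r_0,L).
\end{equation}
\end{theorem}

The exponent $2/3$ cannot be reached, even by convex solutions.

\begin{theorem}\label{thm:sharp}
Let $1\le l<k\le n$. There are smooth functions $u_\varepsilon$ on $\overline B_{1/2}$, $0<\varepsilon\le1$, with positive principal curvatures and uniformly bounded $C^1$ norms, such that $\kappa_{\max}[u_\varepsilon](0)=1/\varepsilon$, while the functions $(\sigma_k/\sigma_l)(\kappa[u_\varepsilon])$ are uniformly positive and uniformly bounded in $C^{0,2/3}(\overline B_{1/2})$. Moreover $(\sigma_k/\sigma_l)(\kappa[u_\varepsilon])=\Phi(Du_\varepsilon,\varepsilon)$ for one smooth positive function $\Phi$ on $\R^n\times[0,1]$.
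\end{theorem}

\begin{remark}
Thus, for $l\ge1$, the range of $k-l$ and the range of $\alpha$ in Theorem \ref{thm:main} are both optimal, and $\psi$ cannot be allowed to depend on $Du$. An obstruction of the last kind was first found by Guan, Ren and Wang \cite{GRW}. To our knowledge, \eqref{est} is new for $3\le k<n$, $l=k-2$ even when $\psi$ is smooth and nonconstant. For convex solutions it lowers the regularity required in \cite{Liu1,Wang} from $C^{1,1}$ to $C^{0,\alpha}$.
\end{remark}

\begin{remark}
The case $l=0$ is the scalar curvature equation. Qiu and Yan \cite{QY1} point out that their method extends to smooth right-hand sides, which may depend on the normal, but that it does not settle the H\"older case. Theorem \ref{thm:main} gives the a priori estimate in that case for $\psi=\psi(x,u)$. Once \eqref{est} holds, the equation is uniformly elliptic and concave, and for $\alpha<1$ the standard theory \cite{CC} yields an interior $C^{2,\alpha}$ bound.
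\end{remark}

\begin{remark}
One step of the proof uses compactness, so the constant in \eqref{est} is not explicit. The theorem is an a priori estimate for $C^2$ solutions, and we make no claim about viscosity solutions.
\end{remark}

The proof applies to a class of curvature functions that also contains the special Lagrangian curvature.

\begin{corollary}\label{cor:SL}
Let $n\ge3$ and $\Theta=(n-2)\pi/2$, or let $n\ge2$ and $(n-1)\pi/2\le\Theta<n\pi/2$. Let $2/3<\alpha\le1$. Suppose that $u\in C^2(B_{r_0})$ solves
\begin{equation}\label{SL}
\sum_{i=1}^n\arctan\frac{\kappa_i}{\psi(x,u)}=\Theta ,
\end{equation}
and that $u$ and $\psi$ obey the bounds in Theorem \ref{thm:main}. Then $\sup_{B_{r_0/2}}|\kappa[u]|\le C(n,\Theta,\alpha,r_0,L)$.
\end{corollary}

For constant $\psi$ such estimates are due to Qiu and Zhou \cite{QZ}. The case of convex solutions with $n\in\{3,4\}$, $\Theta=\pi$ and $\psi\in C^{1,1}$ is in \cite{Wang}.

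Section \ref{sec:pre} contains the structure conditions and some algebra. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}; the main new ingredients are Lemma \ref{lem:var} and the Pogorelov type estimate of Proposition \ref{prop:pog}. Theorem \ref{thm:sharp} and Corollary \ref{cor:SL} are proved in Sections \ref{sec:sharp} and \ref{sec:SL}. Section \ref{sec:lit} discusses earlier work and the origin of the ideas we use.

\section{Preliminaries}\label{sec:pre}

We write $\Sigma$ for the graph of $u$, $\nu$ for its upward unit normal, $A=-d\nu$ for its shape operator, and $E=(0,\dots,0,1)\in\R^{n+1}$. Principal curvatures are ordered as $\kappa_1\ge\dots\ge\kappa_n$. Functions of $x$ are also regarded as functions on $\Sigma$. The letters $c,C$ denote positive constants that may change from line to line.

Fix $2\le k\le n$ and a symmetric function $f\in C^\infty(\Gamma_k)\cap C(\overline{\Gamma_k})$. Put
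\[
f_i=\frac{\partial f}{\partial\kappa_i},\qquad \cF=\sum_i f_i,\qquad \cN=\sum_if_i\kappa_i^2 .
\]
We shall use the following conditions.
\begin{itemize}
\item[(F1)] $f$ is concave and homogeneous of degree one, $f>0$ and $f_i>0$ in $\Gamma_k$, and $f=0$ on $\partial\Gamma_k$.
\item[(F2)] $f_i\ge c\,\cF f^2/(f^2+\kappa_i^2)$ in $\Gamma_k$ for all $i$.
\item[(F3)] $f_1\ge c\,(f/\kappa_1)^b$ in $\Gamma_k$, where $b=1$ or $b=2$.
\end{itemize}
Under (F1) it is standard that
\[
f_1\le\dots\le f_n,\qquad \sum_if_i\kappa_i=f,\qquad \cF\ge f(1,\dots,1),\qquad |\kappa|\le\sigma_1\le n\kappa_1 .
\]
In particular (F1) and (F2) imply (F3) with $b=2$. Concavity and homogeneity also give
\begin{equation}\label{conc}
\sum_if_i(\kappa)S_{ii}\ge f(\lambda(S))
\end{equation}
for $\kappa\in\Gamma_k$ and every symmetric matrix $S$ with eigenvalues $\lambda(S)\in\overline{\Gamma_k}$.

We quote some known inequalities; see \cite{LT} and \cite[Section 2]{Wang}. As usual, $(\kappa|i)$ is $\kappa$ with the $i$-th entry removed.

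\begin{lemma}\label{lem:known}
Let $\kappa\in\Gamma_k$, $1\le j\le k$ and $0\le l<k$. Then $\kappa_k>0$, $\sigma_{j-1}\ge\kappa_1\cdots\kappa_{j-1}$, and
\begin{gather}
\kappa_i\sigma_{j-1}(\kappa|i)\ge c\,\sigma_j\quad(i\le j),\qquad\qquad \sigma_{j-1}(\kappa|i)\ge c\,\sigma_{j-1}\quad(i\ge j),\label{k1}\\
\frac{\partial}{\partial\kappa_i}\frac{\sigma_k}{\sigma_l}\ge c\,\frac{\sigma_{k-1}(\kappa|i)\,\sigma_l(\kappa|i)}{\sigma_l^2},\qquad\qquad
\sum_i\frac{\partial}{\partial\kappa_i}\frac{\sigma_k}{\sigma_l}\le C\,\frac{\sigma_{k-1}}{\sigma_l},\label{k2}
\end{gather}
with constants depending only on $n$ and $k$.
\end{lemma}

\begin{lemma}\label{lem:quot}
For $0\le l<k\le n$, the function $f=(\sigma_k/\sigma_l)^{1/(k-l)}$ satisfies \textup{(F1)} and \textup{(F3)}, with $b=1$ if $l=0$ and $b=2$ otherwise. If $k-l\le2$, it also satisfies \textup{(F2)}.
\end{lemma}

\begin{proof}
(F1) is classical. By \eqref{k2} and \eqref{k1}, $f_1/f\ge c\,\sigma_l(\kappa|1)/(\kappa_1\sigma_l)$. For $l=0$ this is (F3) with $b=1$. In general it is at least $c\,\sigma_{l+1}/(\kappa_1^2\sigma_l)\ge cf/\kappa_1^2$, by \eqref{k1} and the Newton--Maclaurin inequalities.

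Now let $k-l\le2$. By \eqref{k2}, $f_i/\cF\ge c\,\sigma_{k-1}(\kappa|i)\sigma_l(\kappa|i)/(\sigma_{k-1}\sigma_l)$. If $i\ge k$, this is bounded below by \eqref{k1}. If $i\le k-1$, then $i\le l+1$, and \eqref{k1} gives
\[
\frac{f_i}{\cF}\ge c\,\frac{\sigma_k\sigma_{l+1}}{\kappa_i^2\,\sigma_{k-1}\sigma_l}=c\,\frac{f^2}{\kappa_i^2}.\qedhere
\]
\end{proof}

For $p\in\R^n$ put $W=\sqrt{1+|p|^2}$ and $g=I+p\otimes p$. A graph with gradient $p$ and Hessian $Q$ has as principal curvatures $\kappa$ the eigenvalues of $W^{-1}g^{-1}Q$. When $\kappa\in\Gamma_k$ we write
\[
G(Q,p)=f(\kappa),\qquad \bG=\frac{\partial G}{\partial Q},\qquad |\xi|_G^2=\ip{\bG\xi}{\xi}.
\]

\begin{lemma}\label{lem:graph}
Assume \textup{(F1)} and \textup{(F2)}. If $|p|\le L+1$ and $G(Q,p)=\psi_0>0$, then
\begin{gather*}
\tr\bG\le\cF,\qquad \tr(\bG Q)=\psi_0,\qquad \tr(\bG Q^2)\ge\cN,\qquad |G_p\cdot\xi|\le C|\xi|+C\sqrt{\cN}\,|\xi|_G,\\
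\bG\ge c\,\cF\,(I+Q^2)^{-1},\qquad Q\ge-C\sqrt{\cN/\cF}\;I,
\end{gather*}
with constants depending only on $f$, $L$ and $\psi_0$.
\end{lemma}

\begin{proof}
Take a $g$-orthonormal basis with $Q\omega_i=W\kappa_i\,g\omega_i$. Then $\sum\omega_i\otimes\omega_i=g^{-1}$, and differentiating the eigenvalues gives
\[
\bG=\frac1W\sum_if_i\,\omega_i\otimes\omega_i,\qquad
G_p\cdot\xi=-\psi_0\frac{p\cdot\xi}{W^2}-2\sum_if_i\kappa_i(p\cdot\omega_i)(\xi\cdot\omega_i).
\]
The first four assertions follow, since $|\omega_i|\le1\le|g\omega_i|$. By (F2),
\[
\bG^{-1}=W\sum_i\frac{g\omega_i\otimes g\omega_i}{f_i}\le\frac C{\cF}\sum_i(1+\kappa_i^2)\,g\omega_i\otimes g\omega_i
=\frac C{\cF}\Big(g+\frac{Qg^{-1}Q}{W^2}\Big)\le\frac C{\cF}(I+Q^2).
\]
The last assertion holds because $f_n\ge\cF/n$, so that $\kappa_n^2\le n\cN/\cF$.
\end{proof}

\begin{lemma}\label{lem:det}
Assume \textup{(F1)}. If $\kappa\in\Gamma_k$, $f(\kappa)\le L$ and $\kappa_n\ge-t$ with $t\ge1$, then
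\[
\prod_{i=1}^n\Big(1+\frac{|\kappa_i|}t\Big)\le C(f,L)\sum_{i=0}^{k-1}\sigma_i(\kappa).
\]
\end{lemma}

\begin{proof}
The vector with $k$ entries $1$ and $n-k$ entries $-\delta$ lies in $\Gamma_k$ for some $\delta>0$. So if $\kappa_k\ge t/\delta$, monotonicity gives $L\ge f(\kappa)\ge c\kappa_k$. In any case $|\kappa_i|\le Ct$ for $i\ge k$. The product is therefore at most $C\prod_{i<k}(1+\kappa_i)\le C\sum_{i=0}^{k-1}\kappa_1\cdots\kappa_i$, and Lemma \ref{lem:known} applies.
\end{proof}

\section{Interior curvature estimates}\label{sec:proof}

Throughout this section $f$ satisfies (F1) and (F3). The exponent $\alpha\in(0,1]$ is arbitrary if $b=1$, and $\alpha>2/3$ if $b=2$. We consider $k$-admissible functions $u$ on a closed ball such that
\begin{equation}\label{data}
|Du|\le L,\qquad \psi:=f(\kappa[u])\ge\frac1L,\qquad \|\psi\|_{C^{0,\alpha}}\le L,
\end{equation}
and we put $\psi_0=1/(2L)$.

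\begin{theorem}\label{thm:gen}
Assume also \textup{(F2)}. If $u\in C^2(\overline B_7)$ is $k$-admissible and satisfies \eqref{data}, then $\kappa_1(0)\le C(f,\alpha,L)$.
\end{theorem}

Theorem \ref{thm:main} follows from this and Lemma \ref{lem:quot}. Indeed, $x\mapsto\psi(x,u(x))^{1/(k-l)}$ has a controlled lower bound and $C^{0,\alpha}$ norm, and for each $x_0\in B_{r_0/2}$ we may dilate the graph so that $B_{r_0/4}(x_0)$ becomes $B_7$.

The proof has four parts. Parts I and II bound the curvature wherever $u$ lies below a suitable barrier. Part III builds a barrier on a large ball from a curvature bound on a small ball. Part IV finds the small ball.

\subsection{Part I: the variance of a graph}

Let $\Sigma$ be the graph of a $k$-admissible $C^2$ function over a closed ball $\overline B$. For $P\in\R^{n+1}$ define
\[
\cV(P)=\inf\Big\{\frac12\sum_jt_j|Y_j-P|^2:\ Y_j\in\Sigma,\ t_j>0,\ \sum_jt_j=1,\ \sum_jt_jY_j=P\Big\},
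\]
where the sums are finite and $\inf\emptyset=+\infty$. Thus $\cV(P)+\frac12|P|^2$ is the convex envelope of the restriction of $\frac12|Y|^2$ to $\Sigma$. By Carath\'eodory's theorem and compactness, $\cV$ is lower semicontinuous and a finite infimum is attained. For every $O\in\R^{n+1}$ and every convex combination $P=\sum t_jY_j$ of points of $\Sigma$,
\begin{equation}\label{var}
\cV(P)+\frac12|P-O|^2\le\frac12\sum_jt_j|Y_j-O|^2 .
\end{equation}

The next lemma takes the place of the twice differentiated equation. It involves $n+1$ directions, one more than $\Sigma$ has. The extra direction will pay for the oscillation of $\psi$.

\begin{lemma}\label{lem:var}
Let $P$ lie above $\Sigma$, and let a $C^2$ function $\varphi$ touch $\cV$ from below at $P$. Put
\[
d=\sqrt{2\cV(P)},\qquad N=D\varphi(P),\qquad R=\sqrt{|N|^2+d^2},
\]
and suppose that $\overline B_{2R}(P)$ lies over the open ball $B$. Let $t_j,Y_j$ attain $\cV(P)$. Let $\xi_0,\dots,\xi_n\in\R^{n+1}$ be orthonormal for the inner product
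\[
\ip{\xi}{\xi'}_*=\ip{\xi}{\xi'}+d^{-2}\ip{N}{\xi}\ip{N}{\xi'} .
\]
Let $f_1\le\dots\le f_n$ be the derivatives of $f$ at any point of $\Gamma_k$, and let $0\le f_0\le f_1$. Then
\[
\sum_{i=0}^nf_i\,\big(I+D^2\varphi(P)\big)(\xi_i,\xi_i)\le\sum_{i=1}^nf_i-R\sum_jt_jf(\kappa(Y_j)).
\]
\end{lemma}

\begin{proof}
Let $O=P+N$. The function $\widehat\varphi=\varphi+\frac12|\cdot-O|^2$ has value $R^2/2$ and gradient zero at $P$, and
\begin{equation}\label{avg}
\sum_jt_j|Y_j-O|^2=d^2+|N|^2=R^2 .
\end{equation}
For $Y\in\Sigma$, apply \eqref{var} to the combination $(1-s)\sum t_jY_j+sY$ and let $s\downarrow0$. This gives $|Y-O|\ge R$. So the open ball $B_R(O)$, which contains $P$, lies above $\Sigma$. By \eqref{avg} it touches $\Sigma$ at every $Y_j$. Hence $O=Y_j+R\nu(Y_j)$, and
\[
S_j:=I-RA(Y_j)\ge0\quad\text{on } T_{Y_j}\Sigma .
\]

Let $V=\{\sum s_jY_j:\sum s_j=0\}$, and let $O'$ be the orthogonal projection of $O$ onto the affine space $P+V$, which contains the $Y_j$. All the $Y_j$ are at the same distance $\rho$ from $O'$, and averaging gives $\rho^2=d^2+|P-O'|^2$. Split $\xi\in\R^{n+1}$ as $\xi^V+\xi^\perp$ with $\xi^V\in V$ and $\xi^\perp\perp V$, and define
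\[
\Pi_j\xi=\xi^\perp+\frac{\ip{\xi}{O-O'}}{\rho^2}\,(Y_j-O').
\]
Then $\ip{\Pi_j\xi}{Y_j-O}=0$, so $\Pi_j\xi\in T_{Y_j}\Sigma$. By the Cauchy--Schwarz inequality,
\[
\ip{\xi}{O-O'}^2=\big(\ip{\xi}{N}+\ip{\xi^V}{P-O'}\big)^2\le\rho^2\big(d^{-2}\ip{\xi}{N}^2+|\xi^V|^2\big).
\]
Therefore
\begin{equation}\label{contr}
|\Pi_j\xi|^2\le\ip{\xi}{\xi}_* .
\end{equation}

Since $\xi-\sum t_j\Pi_j\xi\in V$, it equals $\sum s_jY_j$ for some $s_j$ with $\sum s_j=0$. Choose $C^2$ curves $Y_j(s)$ in $\Sigma$ through $Y_j$ with velocity $\Pi_j\xi$, and put $P(s)=\sum(t_j+ss_j)Y_j(s)$. Then $P'(0)=\xi$, and
\begin{align*}
2\widehat\varphi(P(s))&=R^2+s^2(I+D^2\varphi)(\xi,\xi)+o(s^2),\\
|Y_j(s)-O|^2&=R^2+s^2S_j(\Pi_j\xi,\Pi_j\xi)+o(s^2).
\end{align*}
So \eqref{var} gives
\begin{equation}\label{second}
(I+D^2\varphi)(\xi,\xi)\le\sum_jt_jS_j(\Pi_j\xi,\Pi_j\xi).
\end{equation}

Fix $j$ and consider the matrix $\big(S_j(\Pi_j\xi_i,\Pi_j\xi_{i'})\big)_{0\le i,i'\le n}$. By \eqref{contr} it has the form $\Xi^TS_j\Xi$ with $\Xi:\R^{n+1}\to T_{Y_j}\Sigma$ of norm at most one. Its spectrum consists of $0$ and the eigenvalues of $S_j^{1/2}\Xi\Xi^TS_j^{1/2}\le S_j$. So its eigenvalues, in increasing order, are at most
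\[
0,\quad 1-R\kappa_1(Y_j),\quad\dots,\quad 1-R\kappa_n(Y_j).
\]
Since $0\le f_0\le\dots\le f_n$, the trace inequality for symmetric matrices and \eqref{conc} give
\[
\sum_{i=0}^nf_iS_j(\Pi_j\xi_i,\Pi_j\xi_i)\le\sum_{i=1}^nf_i\big(1-R\kappa_i(Y_j)\big)\le\sum_{i=1}^nf_i-Rf(\kappa(Y_j)).
\]
Combining this with \eqref{second} proves the lemma.
\end{proof}

\subsection{Part II: a Pogorelov type estimate with H\"older data}

\begin{definition}
Let $u\in C^2(\overline B_{2\rho})$. A \emph{$K$-barrier for $u$ in $B_\rho$} is a $K$-Lipschitz function $v\ge u$ on $\overline B_{2\rho}$, equal to $u$ outside $B_\rho$, with the following property. At each point $x$ where $v>u$, some $C^2$ function $q$ touches $v$ from below and satisfies, at $x$,
\[
|Dq|+|D^2q|\le K,\qquad \kappa[q]\in\Gamma_k,\qquad f(\kappa[q])\ge1/K .
\]
\end{definition}

\begin{proposition}\label{prop:pog}
Let $u\in C^2(\overline B_{2\rho})$ be $k$-admissible and satisfy \eqref{data}, and let $v$ be a $K$-barrier for $u$ in $B_\rho$. Then
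\[
(v-u)^\beta\kappa_1\le C\quad\text{in } B_\rho,
\]
where $\beta$ and $C$ depend only on $f,\alpha,\rho,K,L$.
\end{proposition}

Condition (F2) is not assumed here, so the proposition applies to every quotient $\sigma_k/\sigma_l$ with $k\ge2$.

\begin{proof}
By scaling we may take $\rho=1$. Fix $0<\gamma\le1/10$ with
\begin{equation}\label{gamma}
2\gamma<\alpha\quad\text{if } b=1,\qquad\qquad \frac{2+4\gamma}3<\alpha\quad\text{if } b=2 .
\end{equation}
A small constant $a>0$ and a large constant $\beta\ge100$ will be fixed below. Let $\cV$ be the variance of the graph over $\overline B_2$, and let $M_*=\max(v-u)^\beta\kappa_1$. We may assume $M_*>0$.

\smallskip\noindent\emph{Step 1: the auxiliary function.}
Put $\eta(x,x_{n+1})=v(x)-x_{n+1}$. For $X\in\Sigma$ over $\overline B_1$ and $0<\tau\le4(K+L)$, let
\[
P=P(X,\tau)=X+\tau\big(E-a\nu(X)\big),\qquad h=\ip{\nu(X)}{E}-a .
\]
If $a$ is small in terms of $K$ and $L$, then $\frac12(1+L^2)^{-1/2}\le h\le1$, the point $P$ lies over $B_{3/2}$ at height at least $\tau/2$ above $\Sigma$, and
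\[
\eta(P)\le\eta(X)-\tau/2 .
\]
As $\eta(X)\le K+L$, the inequality $\eta(P)>0$ forces $X$ to lie over the open ball $B_1$ and $\tau<4(K+L)$. For $0<\varepsilon\le\gamma$ define
\[
\Psi_\varepsilon(t)=t^{1+\varepsilon}+t^{1+\gamma},\qquad
M_\varepsilon=\sup_{X,\tau}\frac{\tau\,\eta_+(P)^\beta}{\Psi_\varepsilon^{-1}(\cV(P))},
\]
where the quotient is zero if $\cV(P)=\infty$. Taylor's formula gives $\tau/2\le\|D^2u\|_\infty\cV(P)$. So the quotient tends to zero uniformly as $\tau\to0$. It is upper semicontinuous, and hence the supremum is finite and attained.

We claim that $\liminf_{\varepsilon\to0}M_\varepsilon\ge M_*$. Let $X$ be a point where $M_*$ is attained, and let $e_1$ be a unit principal direction for $\kappa_1(X)$. The plane through $X$ spanned by $e_1$ and $E-a\nu$ meets $\Sigma$ in a curve
\[
t\mapsto X+te_1+\Big(\frac{\kappa_1t^2}{2h}+o(t^2)\Big)(E-a\nu).
\]
For small $\tau$, the line through $P$ parallel to $e_1$ meets this curve on both sides of $P$, at distances asymptotic to $\sqrt{2h\tau/\kappa_1}$. Using these two points in the definition of $\cV$, we get $\limsup_{\tau\to0}\cV(P)/\tau\le h/\kappa_1\le 1/\kappa_1$. Since $\lim_{\varepsilon\to0}\Psi_\varepsilon^{-1}(t)\le t$, the claim follows by letting $\varepsilon\to0$ and then $\tau\to0$.

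Fix $\varepsilon$ with $M:=M_\varepsilon\ge M_*/2$, and write $\Psi=\Psi_\varepsilon$. It suffices to reach a contradiction when $M$ is large. From now on $c$ and $C$ do not depend on $\varepsilon$, $\beta$ or $M$. The symbol $o(1)$ denotes a quantity that tends to zero as $M\to\infty$, at a rate depending only on the data, $a$ and $\beta$.

\smallskip\noindent\emph{Step 2: sizes at the maximum.}
Let $(X,\tau)$ attain $M$, and put
\[
\eta=\eta(P),\qquad \varrho=\frac{\eta^\beta}M,\qquad s=\tau\varrho,\qquad d=\sqrt{2\cV(P)} .
\]
Then $\varrho=o(1)$, $\beta\varrho/\eta=o(1)$, $s\le1$, and $d^2=2\Psi(s)\le4\tau\varrho$. Some point of $\Sigma$ is within distance $d$ of $P$, so $\tau\le Cd$. Also $\kappa_1(X)\le M_*/\eta(X)^\beta\le2/\varrho$. Thus
\begin{equation}\label{size}
\tau\le Cd,\qquad d\le C\varrho,\qquad |A|\le C/\varrho ,
\end{equation}
where $A=A(X)$ and the constants depend only on $n$ and $L$. We now fix $a$ so small that $a\tau|A|\le1/2$. Define
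\[
m=s\Psi'(s),\qquad m'=s^2\Psi''(s),\qquad r=\frac m{h\tau}.
\]
The form of $\Psi$ and \eqref{size} give
\begin{equation}\label{size2}
\frac12d^2\le m\le\frac{11}{20}d^2,\qquad m'\ge\gamma s^{1+\gamma}\ge c\,d^{2+2\gamma},\qquad cd\le r\le C\varrho .
\end{equation}

\smallskip\noindent\emph{Step 3: the test function.}
We have $dP=(I+a\tau A)\,dX+(E-a\nu)\,d\tau$. So $(X,\tau)\mapsto P$ is a local $C^1$ diffeomorphism, and we regard $\tau$ as a function of $P$. Its gradient is $D\tau=\nu/h$. Hence $\tau$ is $C^2$, $|D^2\tau|\le C|A|$, and
\[
D^2\tau=-\widehat A/h\quad\text{on } T_X\Sigma,\qquad\text{where } \widehat A=A(I+a\tau A)^{-1}.
\]
Let $q$ be the function touching $v$ from below at the projection of $P$. From now on $\eta$ denotes the $C^2$ function $q(x)-x_{n+1}$, whose value at $P$ is unchanged. By the definition of $M$, the function
\[
\varphi=\Psi(\tau\eta^\beta/M)
\]
touches $\cV$ from below at $P$. At that point,
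\begin{align}
N&=D\varphi=r\nu+\frac{m\beta}\eta D\eta,\notag\\
D^2\varphi&=\frac m\tau D^2\tau+\frac{m\beta}{\tau\eta}(D\tau\otimes D\eta+D\eta\otimes D\tau)+\frac{m\beta}\eta D^2\eta+\frac{m\beta(\beta-1)}{\eta^2}D\eta\otimes D\eta+\frac{m'}{m^2}N\otimes N.\label{hess}
\end{align}
By \eqref{size} and \eqref{size2}, the first four terms of \eqref{hess} are bounded by $C$. Moreover
\[
|N-r\nu|\le C\beta d^2/\eta=o(1)\,d^2/r .
\]
With $R=\sqrt{|N|^2+d^2}$, we have $R-|N|\ge d^2/(2R)$. It follows that
\begin{equation}\label{R}
\frac r2\le\ip{N}{\nu}\le R\le Cr,\qquad R-r\ge c\,\frac{d^2}r .
\end{equation}
In particular $R=o(1)$, so Lemma \ref{lem:var} applies.

Let $e_1,\dots,e_n$ be orthonormal principal directions at $X$, and evaluate $f_i$ at $\kappa=\kappa(X)$. Put $\eta_i=\ip{D\eta}{e_i}$ and
\[
z=\sum_iz_ie_i,\qquad z_i=\frac{\ip{N}{e_i}}d=\frac{m\beta}{d\eta}\,\eta_i .
\]
Then $|z|=o(1)\,d/r=o(1)$. On $T_X\Sigma$ the inner product $\ip{\cdot}{\cdot}_*$ has matrix $I+z\otimes z$. So the vectors
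\[
\xi_i=(I+z\otimes z)^{-1/2}e_i=e_i-\mu z_iz\qquad(1\le i\le n),
\]
where $0<\mu\le1/2$, are orthonormal for it. Complete them to an orthonormal basis by a vector $\xi_0$.

\smallskip\noindent\emph{Step 4: the tangential directions.}
We claim that
\begin{equation}\label{tang}
\sum_{i=1}^nf_i\,(I+D^2\varphi)(\xi_i,\xi_i)\ge\cF-r\psi(X).
\end{equation}
On $T_X\Sigma$ the second term of \eqref{hess} vanishes, and the fifth is nonnegative. Next,
\begin{equation}\label{t1}
|\xi_i|^2\ge1-z_i^2,\qquad
\frac{m\beta(\beta-1)}{\eta^2}\ip{D\eta}{\xi_i}^2=\Big(1-\frac1\beta\Big)\frac{d^2}m\,\frac{z_i^2}{1+|z|^2}\ge\frac74z_i^2 .
\end{equation}

For the first term of \eqref{hess}, note that the eigenvalues of $\widehat A$ satisfy $\widehat\kappa_i\le\kappa_i-\frac23a\tau\kappa_i^2$ and $|\widehat\kappa_i|\le2|\kappa_i|$. We also have $r\tau\ge d^2/2$, $r|A|\le C$ and $r|z|=o(1)\,d$. Hence
\begin{equation}\label{t2}
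\begin{aligned}
\frac m\tau D^2\tau(\xi_i,\xi_i)&=-r\widehat\kappa_i+2\mu r\widehat\kappa_iz_i^2-\mu^2rz_i^2\widehat A(z,z)\\
&\ge-r\kappa_i+\frac a3d^2\kappa_i^2-\Big(\frac14z_i^2+4r^2|z|^2\kappa_i^2\Big)-o(1)z_i^2\ \ge\ -r\kappa_i-\frac12z_i^2 .
\end{aligned}
\end{equation}

For the third term, let $\nu'=-D\eta/|D\eta|$ and $A'$ be the normal and the shape operator of the graph of $q$. Then $D^2\eta=|D\eta|A'$ on $\nu'^\perp$, and $|D\eta|\ge1$. The eigenvalues of $A'$ lie in a fixed compact subset of $\Gamma_k$. So those of $A'-c_0I$ lie in $\Gamma_k$ for a fixed $c_0>0$. The vectors
\[
e_i'=e_i-\frac{\ip{e_i}{\nu'}}{1+\ip{\nu}{\nu'}}(\nu+\nu')
\]
form an orthonormal basis of $\nu'^\perp$. Since $|\nu+\nu'|\ge c$, they satisfy $|\xi_i-e_i'|\le C|\eta_i|+o(1)$. Using \eqref{conc} for $A'-c_0I$ and the bound $|D^2\eta|\le K$, we obtain
\[
\sum_if_iD^2\eta(\xi_i,\xi_i)\ge(c_0-o(1))\cF-C\sum_if_i|\eta_i|\ge-C\sum_if_i\eta_i^2 .
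\]
Therefore
\begin{equation}\label{t3}
\frac{m\beta}\eta\sum_if_iD^2\eta(\xi_i,\xi_i)\ge-C\frac{d^2\eta}{m\beta}\sum_if_iz_i^2\ge-\frac C\beta\sum_if_iz_i^2\ge-\frac14\sum_if_iz_i^2,
\end{equation}
where the last inequality fixes $\beta$. Adding \eqref{t1}, \eqref{t2} and \eqref{t3} and using $\sum f_i\kappa_i=\psi(X)$ proves \eqref{tang}.

\smallskip\noindent\emph{Step 5: the extra direction.}
Let $\theta=\ip{N}{\xi_0}/d$, so that $|\xi_0|^2+\theta^2=1$. Orthogonality to $T_X\Sigma$ for $\ip{\cdot}{\cdot}_*$ means that $\xi_0=\lambda\nu-\theta z$ for some $\lambda$. Pairing with $N$ gives $\lambda\ip{N}{\nu}=\theta d(1+|z|^2)$. Hence $|\xi_0|\le C|\theta|d/r\le C|\theta|$, and so $\theta^2\ge c$. By \eqref{hess} and \eqref{size2},
\begin{equation}\label{extra}
(I+D^2\varphi)(\xi_0,\xi_0)\ge\frac{m'}{m^2}d^2\theta^2-C|\xi_0|^2\ge c\,d^{2\gamma}-C\frac{d^2}{r^2}.
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.}
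By (F3), \eqref{size} and \eqref{size2}, $f_1\ge c\varrho^b\ge cr^b$. So we may take $f_0=\delta r^b$ in Lemma \ref{lem:var}, with $\delta>0$ small. Since $\sum t_j|Y_j-P|^2=d^2$ and $|P-X|\le Cd$, Jensen's inequality gives
\[
\sum_jt_j\psi(Y_j)\ge\psi(X)-Cd^\alpha .
\]
Lemma \ref{lem:var}, \eqref{tang} and \eqref{extra} now yield
\[
\delta r^b\Big(c\,d^{2\gamma}-C\frac{d^2}{r^2}\Big)+(R-r)\psi(X)\le CRd^\alpha .
\]
As $r\le1$, the negative term is absorbed by means of \eqref{R} once $\delta$ is a small fixed constant. Dividing by $r$, we get
\begin{equation}\label{final}
r^{b-1}d^{2\gamma}+\frac{d^2}{r^2}\le Cd^\alpha .
\end{equation}
If $b=1$, this gives $d^{2\gamma}\le Cd^\alpha$. If $b=2$, the left side is at least
\[
(rd^{2\gamma})^{2/3}(d^2/r^2)^{1/3}=d^{(2+4\gamma)/3}.
\]
In both cases \eqref{gamma} forces $d\ge c$. This contradicts $d\le C\varrho=o(1)$.
\end{proof}

\subsection{Part III: construction of a barrier}

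We deform $u$ by a Hamilton--Jacobi equation $v_t=H(x,Dv)$. Along a characteristic, the position, gradient and Hessian evolve by
\begin{equation}\label{char}
\dot x=-H_p,\qquad \dot p=H_x,\qquad \dot Q=H_{xx}+H_{xp}Q+QH_{px}+QH_{pp}Q .
\end{equation}
Thus $\frac d{dt}G(Q,p)=\cD H$, where for a function $\phi(x,p)$ we set
\[
\cD\phi=\tr\big[\bG(\phi_{xx}+\phi_{xp}Q+Q\phi_{px}+Q\phi_{pp}Q)\big]+G_p\cdot\phi_x,\qquad \nabla\phi=\phi_x+Q\phi_p .
\]
These operations obey the chain rule $\cD(\chi\circ\phi)=\chi'\,\cD\phi+\chi''\,|\nabla\phi|_G^2$.

\begin{lemma}\label{lem:ham}
Assume \textup{(F2)} and let $0<\rho\le1/2$. There is a smooth function $H(x,p)$, depending only on $f,L,\rho$, that is superlinear in $p$, has $H_{pp}>0$, and has the following properties for $|p|\le L+1$.
\begin{itemize}
\item[(i)] $H>0$ if $|x|\le5/4$, and $H<0$ if $7/4\le|x|\le5$.
\item[(ii)] $\cD H>0$ if $\rho\le|x|\le5$ and $G(Q,p)=\psi_0$.
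\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma=\rho/(10(L+1))$, and put
\[
\phi_1=-x\cdot p+\frac\gamma2|p|^2,\qquad \phi=-\frac12|x|^2+\delta e^{m\phi_1},\qquad H=e^{\Lambda\phi}-e^{-\Lambda}.
\]
The constants $m\ge1$, $\delta>0$ and $\Lambda>0$ will be chosen in this order. Clearly $H$ is superlinear in $p$ and $H_{pp}>0$. Write $\lambda=\delta me^{m\phi_1}$. We take $\delta$ so small that $\lambda\le\gamma\le1/8$ for $|x|\le5$, $|p|\le L+1$. Then (i) holds.

In the proof of (ii), $c$ and $C$ depend only on $f$ and $L$. By Lemma \ref{lem:graph} and the bound $\cF\ge c$,
\[
\cD\phi_1\ge\gamma\cN-C\cF-C\sqrt{\cN\cF}\ge\frac{3\gamma}4\cN-\frac C\gamma\cF,\qquad
\cD\Big(-\frac{|x|^2}2\Big)\ge-C\cF-C\sqrt{\cN}\,|x|_G .
\]
Since $\nabla\phi=-x+\lambda\nabla\phi_1$,
\[
C\sqrt{\cN}\,|x|_G\le\frac{\lambda\gamma}4\cN+\frac C{\lambda\gamma}|\nabla\phi|_G^2+\frac{C\lambda}\gamma|\nabla\phi_1|_G^2 .
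\]
Now $\cD\phi=\cD(-|x|^2/2)+\lambda\cD\phi_1+\lambda m|\nabla\phi_1|_G^2$. We fix $m\ge C/\gamma$ to absorb the last term of the previous display. If $\Lambda$ is large in terms of $\gamma$ and $\min\lambda$, we obtain
\begin{equation}\label{DH}
\frac{\cD H}{\Lambda e^{\Lambda\phi}}=\cD\phi+\Lambda|\nabla\phi|_G^2\ge\frac{\lambda\gamma}2\cN-C_1\cF+\frac\Lambda2|\nabla\phi|_G^2,
\end{equation}
with $C_1=C_1(f,L)$. This is positive if $\lambda\gamma\cN>2C_1\cF$.

Suppose instead that $\lambda\gamma\cN\le2C_1\cF$. By Lemma \ref{lem:graph}, $\lambda Q\ge-C\sqrt{\lambda/\gamma}\,I$. So $I+\lambda Q\ge I/2$ if $\delta$ is small enough. Since $1+t^2\le5(1+t)^2$ for $t\ge-1/2$, the same lemma gives
\[
\bG\ge c\,\cF\,(I+Q^2)^{-1}\ge c\,\lambda^2\cF\,(I+\lambda Q)^{-2}.
\]
On the other hand $\nabla\phi=-(I+\lambda Q)(x-\gamma p)-(\gamma+\lambda)p$, so that
\[
|(I+\lambda Q)^{-1}\nabla\phi|\ge|x|-5\gamma|p|\ge\rho/2 .
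\]
Hence $|\nabla\phi|_G^2\ge c\lambda^2\rho^2\cF$, and the right side of \eqref{DH} is positive for large $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:bar}
Assume \textup{(F2)}. Let $u\in C^2(\overline B_6)$ be $k$-admissible and satisfy \eqref{data}. Suppose that $\kappa_1\le M_0$ in $B_{2\rho}$, where $0<\rho\le1/2$. Then $u$ has a $K$-barrier $v$ in $B_3$ with $v-u\ge1/K$ in $B_1$, where $K=K(f,L,\rho,M_0)$.
\end{proposition}

\begin{proof}
Fix a smooth $1$-Lipschitz map of $\R^n$ onto a relatively compact subset of $B_6$ that is the identity on $B_5$. Composing with it in the variable $x$, we may assume that $u$ and the function $H$ of Lemma \ref{lem:ham} are defined for all $x\in\R^n$. Let
\[
\cL(x,\xi)=\sup_p\{-p\cdot\xi-H(x,p)\}.
\]
For small $\varepsilon,T>0$ define
\[
V(x)=\sup_\zeta\Big\{u(\zeta(0))-\int_0^T\cL(\zeta,\dot\zeta)\,dt-\frac{|\zeta(T)-x|^2}{2\varepsilon T}\Big\},
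\]
the supremum being over absolutely continuous curves $\zeta:[0,T]\to\R^n$. The Lagrangian $\cL$ is smooth, autonomous, uniformly superlinear, and has $\cL_{\xi\xi}>0$. By Tonelli's existence theorem and the regularity theorem for such Lagrangians \cite{CV}, the supremum is attained and each maximizer is a smooth extremal. That is, $\zeta$ and $p=-\cL_\xi(\zeta,\dot\zeta)$ solve the first two equations in \eqref{char}, with
\[
p(0)=Du(\zeta(0)),\qquad p(T)=\frac{\zeta(T)-x}{\varepsilon T}.
\]
For small $T$ it follows that $|p(t)|\le L+1$ and $|\zeta(t)-x|\le CT$ on $[0,T]$. The function $V$ is a supremum of paraboloids, and at each point the active one has slope at most $L+1$. So $V$ is $(L+1)$-Lipschitz.

\smallskip\noindent\emph{The sign of $V-u$.}
By the definition of $\cL$, every curve satisfies
\[
u(\zeta(0))-\int_0^T\cL(\zeta,\dot\zeta)\,dt\le u(\zeta(T))+\int_0^TH(\zeta,Du(\zeta))\,dt,
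\]
with equality if $\dot\zeta=-H_p(\zeta,Du(\zeta))$. Use the solution of this differential equation with $\zeta(T)=x$ for a lower bound, and a maximizer for an upper bound. By Lemma \ref{lem:ham}(i), for small $T$,
\[
V-u\ge cT\quad\text{in } B_1,\qquad\qquad V-u\le\frac{\varepsilon L^2T}2-cT\quad\text{in }\overline B_3\setminus B_2 .
\]
Fix $\varepsilon$ so that the last quantity is negative. Define $v=\max\{u,V\}$ in $B_3$ and $v=u$ elsewhere. It remains to produce the functions $q$.

\smallskip\noindent\emph{Lower supports.}
Fix $x\in B_3$ and a maximizer $\zeta$. Let $Q(t)$ solve the third equation in \eqref{char} along $(\zeta,p)$, with $Q(0)=D^2u(\zeta(0))$. We claim that, for as long as $Q$ exists in $[0,T]$, the pair $(Q,p)$ is admissible and
\begin{equation}\label{inv}
G(Q(t),p(t))>\psi_0 .
\end{equation}
At $t=0$ we have $G\ge2\psi_0$. As $f=0$ on $\partial\Gamma_k$, admissibility cannot be lost before $G$ reaches $\psi_0$. If $\zeta$ avoids $B_\rho$, then Lemma \ref{lem:ham}(ii) prevents $G$ from reaching $\psi_0$. If $\zeta$ meets $B_\rho$, then $\zeta(0)\in B_{2\rho}$ for small $T$. In this case $(Q(0),p(0))$ lies in a fixed compact subset of the open set $\{G>\psi_0\}$, and \eqref{inv} holds if $T$ is small in terms of $M_0$. We fix such a $T$.

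For $y$ near $\zeta(0)$, let $\zeta_y$ be the characteristic with initial data $(y,Du(y))$. Suppose that $Q$ exists on $[0,t]$. At $y=\zeta(0)$ the Jacobian matrix $J=\partial\zeta_y/\partial y$ solves $\dot J=-(H_{px}+H_{pp}Q)J$, so it is invertible. By the method of characteristics, the formula
\[
U_t(\zeta_y(t))=u(y)-\int_0^t\cL(\zeta_y,\dot\zeta_y)
\]
defines a $C^2$ function near $\zeta(t)$, with gradient $p(t)$ and Hessian $Q(t)$ at that point. Continue $\zeta_y$ on $[t,T]$ by a translate of $\zeta$. Since $\zeta$ is a maximizer, the function
\[
\xi\mapsto U_t(\zeta(t)+\xi)-\int_t^T\cL(\zeta+\xi,\dot\zeta)-\frac{|\zeta(T)+\xi-x|^2}{2\varepsilon T}
\]
has a local maximum at $\xi=0$. Hence $Q(t)\le(C+1/(\varepsilon T))I$. Together with admissibility this bounds $|Q(t)|$ independently of $t$. So $Q$ exists on all of $[0,T]$. The function
\[
q(x')=U_T(\zeta(T)+x'-x)-\frac{|\zeta(T)-x|^2}{2\varepsilon T}
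\]
touches $V$ from below at $x$, with gradient $p(T)$ and Hessian $Q(T)$. By \eqref{inv} it has the required properties.
\end{proof}

\subsection{Part IV: the first ball}

\begin{lemma}\label{lem:alex}
Let $u_j\in C^2(\overline B_1)$ be $k$-admissible, with $|Du_j|\le L$ and $f(\kappa[u_j])\le L$, and let $u_j\to u$ uniformly. Then for almost every $x_1\in B_1$ there is a quadratic polynomial $q$ with $u-q=o(|x-x_1|^2)$.
\end{lemma}

\begin{proof}
On a smooth $k$-admissible graph and for $1\le i\le k$, the Newton tensor $T_{i-1}=\partial\sigma_i/\partial A$ is positive definite and has trace $(n-i+1)\sigma_{i-1}$. It satisfies
\[
\operatorname{div}_\Sigma(T_{i-1}E^\top)=i\sigma_i\ip{\nu}{E}.
\]
Hence $\int\chi\sigma_i\,dx\le C\int|D\chi|\sigma_{i-1}\,dx$ for cutoff functions $\chi\ge0$. By approximation in $C^2$ this holds for $u_j$. By induction on $i$, the measures
\[
\mu_j=\sum_{i=0}^{k-1}\sigma_i(\kappa[u_j])\,dx
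\]
are locally bounded in $B_1$. Passing to a subsequence, we may assume that $\mu_j\rightharpoonup\mu$. Since $|D^2u_j|\le C\sigma_1(\kappa[u_j])$, the gradient $Du$ is locally of bounded variation.

We use the differentiation theorems for measures and for $BV$ functions \cite[Sections 1.6, 1.7 and 6.1]{EG}, and integrate the expansion of $Du$ along rays. For almost every $x_1$ they give a quadratic polynomial $q$ with $q(x_1)=u(x_1)$ and a number $\mu_0$ such that
\begin{equation}\label{leb}
\int_{B_s(x_1)}|u-q|\,dx=o(s^{n+2}),\qquad |\mu-\mu_0\,dx|(B_s(x_1))=o(s^n).
\end{equation}
Fix such a point and center all balls at it. Let $w$ be either $u-q$ or $q-u$, let $w_j$ be defined likewise with $u_j$, and put $S(s)=s^{-2}\max_{\overline B_s}w\ge0$. We must show that $S(s)\to0$.

Fix $\varepsilon>0$; the constants below may depend on $\varepsilon$ and $q$. We claim that for some $s_0>0$,
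\begin{equation}\label{double}
s\le s_0\ \text{ and }\ S(s)\ge\varepsilon\quad\Longrightarrow\quad S(2s)>2S(s).
\end{equation}
Suppose that $S:=S(s)\ge\varepsilon$ and $S(2s)\le2S$. Pick $x_s\in\overline B_s$ with $w(x_s)=Ss^2$. For $|y-x_s|\le s/8$, the function $w-16S|x-y|^2$ is at least $\frac34Ss^2$ at $x_s$ and is negative on $\partial B_{2s}$. So for large $j$, the function $w_j-16S|x-y|^2$ attains its maximum over $\overline B_{2s}$ at an interior point that belongs to the compact set
\[
Z=\{x\in\overline B_{2s}:w(x)\ge Ss^2/2\}.
\]
At such a point $y=x-Dw_j/(32S)$ and $D^2w_j\le32S\,I$. If $w=q-u$, this bounds $D^2u_j$ from below by $-CS\,I$. If $w=u-q$, it bounds $D^2u_j$ from above by $CS\,I$, and admissibility gives the lower bound again. In both cases $\kappa_n[u_j]\ge-t$ with $t=CS\ge1$. By Lemma \ref{lem:det},
\[
\det\Big(I-\frac{D^2w_j}{32S}\Big)\le C\prod_{i=1}^n\Big(1+\frac{|\kappa_i|}t\Big)\le C\sum_{i=0}^{k-1}\sigma_i(\kappa[u_j]).
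\]
The area formula gives $\mu_j(Z)\ge cs^n$, and hence $\mu(Z)\ge cs^n$. But \eqref{leb} gives $|Z|=o(s^n)$ and then $\mu(Z)=o(s^n)$. This proves \eqref{double}.

If $S(s)\ge\varepsilon$ for some $s\le s_0$, iterating \eqref{double} gives $s'\in(s_0,2s_0]$ with $S(s')\ge\varepsilon s_0/s$. Since $S$ is bounded on $[s_0,2s_0]$, this is impossible for small $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Suppose that $u_j$ satisfy the hypotheses and $\kappa_1[u_j](0)\to\infty$. We may assume that $u_j(0)=0$ and $u_j\to u$ uniformly. Take $x_1\in B_1$ and $q$ as in Lemma \ref{lem:alex}.

For each $\varepsilon>0$, the function $u-q-\varepsilon|x-x_1|^2$ has a strict local maximum at $x_1$. So $u_j-q-\varepsilon|x-x_1|^2$ has local maxima at points tending to $x_1$. The set of admissible pairs with $G\ge2\psi_0$ is closed, and it is stable under increasing the Hessian. Letting $j\to\infty$ and then $\varepsilon\to0$, we find that $q$ is $k$-admissible at $x_1$ and $f(\kappa[q](x_1))\ge2\psi_0$.

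Choose $\varepsilon$ small and then $s$ small, so that $|u-q|\le\varepsilon s^2/16$ on $\overline B_s(x_1)$ and
\[
q_1=q+\varepsilon\Big(\frac{s^2}2-|x-x_1|^2\Big)
\]
is $k$-admissible there with $f(\kappa[q_1])\ge\psi_0$. For large $j$ we have $q_1<u_j$ on $\partial B_s(x_1)$ and $q_1-u_j\ge\varepsilon s^2/8$ in $B_{s/2}(x_1)$. Thus $\max\{u_j,q_1\}$, extended by $u_j$ outside $B_s(x_1)$, is a $K$-barrier with $K$ independent of $j$. By Proposition \ref{prop:pog}, $\kappa_1[u_j]$ is bounded in $B_{s/2}(x_1)$ uniformly in $j$.

Proposition \ref{prop:bar}, applied with center $x_1$ and $\rho=s/4$, now gives barriers in $B_3(x_1)$ with constants independent of $j$. A second application of Proposition \ref{prop:pog} bounds $\kappa_1[u_j]$ uniformly in $B_1(x_1)$. This ball contains the origin, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

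We use hypersurfaces of revolution about the $x_1$-axis. Write $x=(x_1,x')$. For $|t|\le1$ let
\[
x_1=\varepsilon t+t^3,\qquad \rho=2-\frac\varepsilon2t^2-\frac34t^4\ \ge\frac34 .
\]
This defines $t$ and $\rho$ as smooth functions of $x_1\in[-1,1]$, with $d\rho/dx_1=-t$. Put
\[
u_\varepsilon(x)=-\sqrt{\rho(x_1)^2-|x'|^2},\qquad x\in\overline B_{1/2}.
\]
These functions are smooth and uniformly bounded in $C^1$. The graph has the principal curvature $\kappa'$ with multiplicity one and $\kappa''$ with multiplicity $n-1$, where
\[
\frac1{\kappa'}=(\varepsilon+3t^2)(1+t^2)^{3/2},\qquad \kappa''=\frac1{\rho\sqrt{1+t^2}} .
\]
Both are positive, and $\kappa_{\max}(0)=\kappa'(0)=1/\varepsilon$. For $1\le j\le n$,
\[
\frac{\sigma_j}{\kappa'}=\binom{n-1}{j-1}(\kappa'')^{j-1}+\binom{n-1}j\frac{(\kappa'')^j}{\kappa'}
\]
is a smooth positive function of $(t^2,\varepsilon)\in[0,1]^2$. Since $l\ge1$, we get $\sigma_k/\sigma_l=\Phi_0(t^2,\varepsilon)$ with $\Phi_0$ smooth and positive on $[0,1]^2$. For any two parameters $t$ and $\bar t$,
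\[
|t^2-\bar t^2|\le|t^3-\bar t^3|^{2/3}\le|x_1(t)-x_1(\bar t)|^{2/3}.
\]
This gives the uniform $C^{0,2/3}$ bound. Finally, a direct computation shows that
\[
t^2=\frac{(\partial_1u_\varepsilon)^2}{1+|D_{x'}u_\varepsilon|^2}.
\]
Extending $\Phi_0$ to a smooth positive function on $[0,\infty)\times[0,1]$, we obtain $\Phi$. \qed

\section{Proof of Corollary \ref{cor:SL}}\label{sec:SL}

Put $\vartheta=n\pi/2-\Theta$. Then either $\vartheta=\pi$ and $n\ge3$, or $0<\vartheta\le\pi/2$. For $t>0$ let
\[
\theta_i=\frac\pi2-\arctan\frac{\kappa_i}t\in(0,\pi),\qquad S(\kappa,t)=\sum_i\theta_i .
\]
Equation \eqref{SL} reads $S(\kappa,\psi)=\vartheta$. We solve it for $\psi$ and verify (F1) and (F2).

On the set $\{S=\vartheta\}$ we have $2t\,\partial_tS=\sum\sin2\theta_i>0$. This is clear if all $\theta_i\le\pi/2$, since they are not all equal to $\pi/2$. Otherwise $\vartheta=\pi$ and $\sum_{i<n}\theta_i=\pi-\theta_n<\pi/2$, so that
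\[
\sum_{i<n}\sin2\theta_i>\sin\Big(2\sum_{i<n}\theta_i\Big)=-\sin2\theta_n .
\]
Also $S\to n\pi/2>\vartheta$ as $t\to\infty$. So the equation $S(\kappa,t)=\vartheta$ has at most one root $t=f(\kappa)$, and it has one exactly when $S<\vartheta$ for small $t$.

For $\vartheta\le\pi/2$ this last condition means $\kappa\in\Gamma_n$. For $\vartheta=\pi$ it requires $\kappa_{n-1}>0$, and it then holds if $\kappa_n\ge0$. If $\kappa_{n-1}>0>\kappa_n$, then $S-\pi=\sum_i\arctan(t/\kappa_i)$. By the strict subadditivity of $\arctan$ on $(0,\infty)$, this is negative for small $t$ exactly when $\sum1/\kappa_i<0$, that is, when $\sigma_{n-1}>0$. So for $\vartheta=\pi$ the domain of $f$ is $\{\kappa_{n-1}>0,\ \sigma_{n-1}>0\}=\Gamma_{n-1}$.

The function $f$ is smooth and homogeneous of degree one. The set
\[
\{f\ge1\}=\Big\{\kappa\in\R^n:\sum_i\arctan\kappa_i\ge\Theta\Big\}
\]
is closed in $\R^n$. It is convex because $\Theta\ge(n-2)\pi/2$, by \cite[Lemma 2.1]{Yuan}. Hence $f$ is concave and tends to zero at the boundary of its cone. Implicit differentiation shows that $f_i(f^2+\kappa_i^2)$ is positive and independent of $i$. Therefore
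\[
f_i\ge\frac{\cF}n\,\frac{f^2}{f^2+\kappa_i^2}.
\]
Thus (F1) and (F2) hold with $k=n-1$ or $k=n$, and so does (F3) with $b=2$. Every solution of \eqref{SL} is $k$-admissible and satisfies $f(\kappa[u])=\psi$. Theorem \ref{thm:gen} applies after rescaling. \qed

\section{Some related literature}\label{sec:lit}

We begin with the Hessian equations. Li and Wu \cite{LW1} proved the interior estimate for $\sigma_2(D^2u)=1$ in all dimensions, and Chen, Zhou and Zhu \cite{CZZ} extended it to H\"older right-hand sides. Hung, Liu and Trudinger \cite{HLT} treated the quadratic Hessian and Monge--Amp\`ere equations with Dini continuous right-hand sides by a three-point maximum principle. Their method, like ours, does not differentiate the equation. For Hessian quotients with $k-l\le2$ and constant right-hand side, estimates on the whole cone are due to Qiu and Yan \cite{QY2} and to Li and Wu \cite{LW3}. For $C^2$ right-hand sides and semiconvex solutions they are due to Dong and Zhang \cite{DZ}.

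For the scalar curvature equation with Lipschitz right-hand side, Chen, Jian and Zhou \cite{CJZ} treated convex solutions and Liang \cite{Liang} treated semiconvex ones. The proofs in \cite{Liu1,Wang} for quotients combine the test function of Guan and Qiu \cite{GQ} with special concavity inequalities for the operator, such as those of \cite{DZ,LW2}. No such inequality is needed here. Singularities of type $C^{1,1/3}$, as in the limit of the examples of Section \ref{sec:sharp}, were found for the special Lagrangian curvature equation by Qiu and Tao \cite{QT}.

Our overall plan comes from earlier work. Reducing an interior estimate to a Pogorelov estimate of Chou--Wang type \cite{CW} and the existence of a barrier goes back to Mooney \cite{Mooney} and to Li and Wu \cite{LW1}. It was carried out for curvature equations in \cite{QY1,HM}, where the barrier solves an auxiliary Dirichlet problem and is compared with the solution at pairs of points; see also \cite{Zhou}. We obtain the barrier from a Hamilton--Jacobi flow instead. The Hamiltonian in Lemma \ref{lem:ham} is modelled on the test functions in the doubling arguments of \cite{GQ,Qiu}. Starting a doubling argument at a point where a limit is twice differentiable is the strategy of Shankar and Yuan \cite{SY}.

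Parts I and II also draw on known ideas. The second variation of a convex envelope is used by Alvarez, Lasry and Lions \cite{ALL}. Replacing the largest principal curvature by the curvature of inscribed balls is the method of Andrews, Langford and McCoy \cite{ALM}, and Brendle \cite{Brendle} observed that it produces a favourable gradient term. Absorbing the oscillation of the data by a strictly concave modulus, here $\Psi^{-1}$, is the device of Ishii and Lions \cite{IL}. The displacement by $E-a\nu$ is a finite form of the weight $\ip{\nu}{E}-a$ used in \cite{SUW}.

\end{document}
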